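\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\inner}[2]{\langle#1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Resurgence of the heat kernel on root systems and Riemannian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The small-time expansion of a heat kernel is in general divergent. It is expected to be resurgent, with Borel singularities at the complex geodesics and with integer Stokes constants. We prove this for the Riemannian symmetric spaces of the compact and of the noncompact type, in every rank, as a special case of a theorem on root systems with positive multiplicities. The Stokes constants are given by parabolic Kazhdan--Lusztig $R$-polynomials. The Borel sum is the noncompact heat kernel, and the compact heat kernel is a convergent series of Borel sums, one for each geodesic.
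\end{abstract}

\maketitle

\section*{Introduction}

At two nearby points at distance $r$, the heat kernel of an $N$-dimensional Riemannian manifold has the Minakshisundaram--Pleijel expansion
\begin{equation}\label{eq:MP}
(4\pi t)^{-N/2}e^{-r^2/4t}\sum_{j\ge 0}u_jt^j\,.
\end{equation}
The series usually diverges, even for an analytic metric. The hyperbolic plane shows what the divergence can mean. Its heat kernel is
$$
\frac{\sqrt2\,e^{-t/4}}{(4\pi t)^{3/2}}\int_r^\infty\frac{s\,e^{-s^2/4t}}{\sqrt{\cosh s-\cosh r}}\;ds\,.
$$
This is a Laplace integral in $\xi=s^2/4$, and the integrand is singular at $s=\pm r+2\pi in$, $n\in\Z$. These numbers are the lengths of the complex geodesics joining the two points. For imaginary $r$ they become, up to a factor $i$, the lengths of real geodesics on the sphere. The example suggests three statements, which together are called the \emph{resurgence} of the heat kernel.
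\begin{enumerate}
\item[(R1)] The Borel transform $\sum_ju_j(\xi-r^2/4)^j/j!$ continues analytically along every path avoiding the points $s^2/4$, where $s$ is the length of a complex geodesic.
\item[(R2)] Its singularity at such a point reproduces the series attached to that geodesic, multiplied by an integer, the \emph{Stokes constant}.
\item[(R3)] The heat kernel is recovered exactly from the Borel sums of these series.
\end{enumerate}

This picture goes back to Balian and Bloch \cite{BB} in quantum mechanics. For heat kernels it was put forward by Kontsevich \cite{K} and has recently been developed by Li, Li and Tang \cite{LLT}. The cases in which it has been confirmed rest on explicit formulas. On compact Lie groups the sum over geodesics is exact and there are no Borel singularities \cite{Do}. For spheres and hyperbolic spaces one has integrals like the one above; see \cite{Cam} and Dunne \cite{Dn}. The sub-Riemannian heat kernel of the Heisenberg group is studied by Tang \cite{T}. In higher rank, the possible singular points for $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$ are read off in \cite{LLT} from the inverse Abel transform. We know of no proof of (R1)--(R3) for an irreducible space of higher rank with an odd root multiplicity.

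In this paper we prove (R1)--(R3) for all Riemannian symmetric spaces of the noncompact type and their simply connected compact duals, and we compute the Stokes constants. We work in the setting of Ramanujan's Master theorem on root systems, due to \'Olafsson and Pasquale \cite{OP}. They regard the compact and noncompact theories as two real forms of one theory on a complex torus, with arbitrary positive multiplicities. They then deform the contour of an inverse hypergeometric Fourier transform until it produces a Jacobi series. The heat kernel has Gaussian coefficients, which lie outside their Hardy class, and the contour cannot be translated to infinity. We rotate it instead. This continues the noncompact heat kernel to negative time, and the Jacobi series of the compact heat kernel is obtained from it as
\begin{equation}\label{eq:vague}
p(t,x)=(4\pi t)^{-N/2}\sum_{\gamma}e^{\mp i\pi\operatorname{ind}(\gamma)/2}\,\cS^\pm_\gamma(t)\,.
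\end{equation}
Here $\gamma$ runs over the geodesics from the base point to $x$, $\operatorname{ind}$ is the Morse index, and $\cS_\gamma^\pm$ are the two lateral Borel sums of the series of $\gamma$. The sum over geodesics takes the place of the sum of residues in \cite{OP}. Nongeometric multiplicities are needed even for symmetric spaces, since one step of the proof continues $m$ to $-m$. The full statement is Theorem \ref{thm:main}.

The second ingredient is a recursion for the coefficients $u_j$, proved in Section \ref{sec:coeff}. It is modelled on the equations of the rational Dunkl heat kernel \cite{Du,Ro}, with the finite Weyl group replaced by the affine one. Operators built from all affine reflections occur in work of Cherednik \cite{Che} and, in rank one, of Chapon \cite{Cha}. In Section \ref{sec:b} the recursion becomes a Fuchsian differential equation in $\ell^1$, which gives (R1). For finite systems this passage is due to Balser, Jurkat and Lutz \cite{BJL}. The contour is rotated in Section \ref{sec:f}. The theorem is stated in Section \ref{sec:statement} and proved in Section \ref{sec:proof}, using the Hecke relations of Heckman and Opdam \cite{HO}. Braid relations for Stokes matrices of related finite systems were found by Xu \cite{Xu}. Section \ref{sec:ex} contains examples.

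\section{Notation and preliminaries}

\subsection{Root systems and walls}
Let $\fa$ be a Euclidean space of dimension $l$, identified with its dual. The inner product is extended bilinearly to $\fa_\C$, and $|\cdot|$ is the Hermitian norm. Let $\Sigma$ be a root system spanning $\fa$, not necessarily reduced, with Weyl group $W$, positive roots $\Sigma^+$ and open chamber $\fa^+$. Let $m$ be a $W$-invariant function on $\Sigma$, with $m_\alpha=0$ for $\alpha\notin\Sigma$. We assume $m>0$, except in Sections \ref{sec:coeff} and \ref{sec:b}, where $m$ may be complex. With $\alpha$ running over $\Sigma^+$, set
$$
N=l+\sum m_\alpha,\quad \rho=\tfrac12\sum m_\alpha\alpha,\quad
\varpi(x)=\prod\alpha(x)^{m_\alpha/2},\quad \sigma(x)=\prod(\sin\alpha(x))^{m_\alpha/2}.
$$
The triple $(\fa,\Sigma,m)$ is \emph{geometric} if it comes from a symmetric space $G/K$ of the noncompact type. Then $N=\dim G/K$, and $U/K$ denotes the simply connected compact dual. A point $x\in\fa_\C$ stands for $\exp(ix)$ in the complex torus. Thus $\fa$ parametrizes the compact form and $i\fa$ the noncompact one.

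A \emph{wall} is a hyperplane $H=\{\beta(x)=\pi n\}$ with $n\in\Z$, $\beta\in\Sigma^+$ and $2\beta\notin\Sigma$. We use the same word for its complexification. Let $\nu_H$ be a unit normal, $a_H$ the corresponding signed distance to $H$, and $s_H$ the reflection in $H$. Put
$$
k_H=\tfrac12m_\beta\quad(n\text{ odd}),\qquad k_H=\tfrac12(m_\beta+m_{\beta/2})\quad(n\text{ even}).
$$
The $s_H$ generate the affine Weyl group $W_a=W\ltimes\Gamma$, where $\Gamma$ is the lattice spanned by the vectors $2\pi\beta/|\beta|^2$. The function $k$ is $W_a$-invariant, and $\sum_{H\ni y}k_H=(N-l)/2$ for all $y\in\Gamma$. Define
$$
E_y(x)=\tfrac14\inner{x-y}{x-y},\qquad Q_y=E_y-E_0\qquad(y\in\Gamma).
$$
Then
\begin{equation}\label{eq:reflE}
E_{s_Hy}(x)-E_y(x)=a_H(x)\,a_H(y)\,.
\end{equation}
In the geometric case, the curves $\tau\mapsto\exp(i\tau(x-y))K_\C$, $y\in\Gamma$, are complex geodesics from the base point to $x$, of squared length $4E_y(x)$. If $x$ is on no wall, there are no others.

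Let $\cD$ be the open set where $Q_y\neq0$ for all $y\ne0$. It contains $i\fa$ and the open Voronoi cell of $\Gamma$. So it covers all of $G/K$, and all of $U/K$ except the cut locus. We call $x$ \emph{generic} if the numbers $E_y(x)$ are pairwise distinct. Then $x$ is on no wall, and $x-y\in\cD$ for all $y\in\Gamma$.

\subsection{Alcoves and $R$-polynomials}
Let $\mathcal C\subset\fa^+$ be the open alcove with $0$ in its closure. It lies in the open Voronoi cell. Let $S$ be the set of reflections in its facets. For $s=s_H\in S$ write $k_s=k_H$, choose $a_s=a_H$ positive on $\mathcal C$, and put $v_s=e^{i\pi k_s}$.

Set $\cW=\{w\in W_a:w\mathcal C\subset\fa^+\}$. The map $w\mapsto w^{-1}(0)$ is a bijection of $\cW$ onto $\Gamma$, and $x-w^{-1}(0)$ is $W$-conjugate to $wx$. Let $k(w)$ be the sum of the $k_H$ over the walls separating $\mathcal C$ from $w\mathcal C$. In the geometric case $2k(w)$ is the Morse index of the geodesic with initial vector $wx$, $x\in\mathcal C$.

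For $w\in\cW$ and $s\in S$ there are three possibilities. Either $ws\in\cW$ is longer than $w$, written $ws>w$, or $ws\in\cW$ is shorter, written $ws<w$, or $ws\notin\cW$. In the last case the common facet of $w\mathcal C$ and $ws\mathcal C$ lies in a wall through $0$. Define Laurent polynomials $r_{u,w}$ in the $v_s$, for $u,w\in\cW$, by $r_{u,e}=\delta_{u,e}$ and, when $ws>w$,
\begin{equation}\label{eq:R}
r_{u,ws}=\begin{cases}
r_{us,w}+(v_s-v_s^{-1})\,r_{u,w}&\text{if }us>u,\\
r_{us,w}&\text{if }us<u,\\
v_s\,r_{u,w}&\text{if }us\notin\cW.
\end{cases}
\end{equation}
These are Deodhar's parabolic $R$-polynomials \cite{De}, normalized as in \cite{So} and with unequal parameters allowed. We write $\bar r_{u,w}$ for the result of replacing each $v_s$ by $v_s^{-1}$.

\subsection{Hypergeometric functions}
The facts in this subsection are in \cite{HO} and \cite[Part I, Chapters 2 and 4]{HS}. The operator
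$$
L=\Delta+\sum_{\alpha\in\Sigma^+}m_\alpha\cot\alpha(x)\,\partial_\alpha-|\rho|^2
$$
is $W_a$-invariant. By the partial fraction expansion of $\sin^{-2}$, its Schr\"odinger form can be written as
\begin{equation}\label{eq:schr}
\sigma L\sigma^{-1}=\Delta-\sum_Hk_H(k_H-1)\,a_H^{-2}\,.
\end{equation}
The hypergeometric system with parameter $\lambda\in\fa_\C$ is $W_a$-invariant and contains the equation $L\psi=-\inner\lambda\lambda\psi$. Let $F_\lambda$ be its $W$-invariant solution with $F_\lambda(0)=1$. On the tube $\cT=\fa+i\fa^+$ one has the Harish-Chandra solutions
$$
\Psi_\lambda(x)=\sigma(x)^{-1}\sum_\mu\gamma_\mu(\lambda)\,e^{i\inner{\lambda+\mu}{x}}\,.
$$
Here $\mu$ runs over the sums of elements of $2\Sigma^+$, $\gamma_0=1$, and
\begin{equation}\label{eq:HC}
\inner{\mu}{\mu+2\lambda}\,\gamma_\mu=\sum_{\alpha\in\Sigma^+}m_\alpha(m_\alpha+2m_{2\alpha}-2)|\alpha|^2\sum_{n\ge1}n\,\gamma_{\mu-2n\alpha}\,.
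\end{equation}
For generic $\lambda$, the function $F_\lambda$ is a constant multiple of $\sum_{w\in W}c(-w\lambda)\Psi_{w\lambda}$, where $c$ is Harish-Chandra's function. The function $1/c(\lambda)$ is a product of quotients of gamma functions in the variables $\lambda_\beta=\inner\lambda\beta/|\beta|^2$, $\beta\in\Sigma^+$. It is holomorphic and of polynomial growth as long as each $\lambda_\beta$ has nonnegative real part or stays at a fixed distance from the negative axis.

We need two more properties of the system.
\begin{enumerate}
\item[(H1)] Let $q_j$ be a homogeneous basis of the $W$-harmonic polynomials. If $\psi$ is a solution, the vector $Y$ with entries $(1+|\lambda|)^{-\deg q_j}\partial(q_j)\psi$ satisfies a linear first order system off the walls, and $|dY|\le(C|\lambda|+C')|Y|$. Here $C$ depends only on $\Sigma$, while $C'$ depends also on $m$ and on a lower bound for the distance to the walls.
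\item[(H2)] If $2k_H\notin\Z$, then near a point lying on the wall $H$ only, every solution is $\psi_1+a_H^{1-2k_H}\psi_2$ with $\psi_1,\psi_2$ holomorphic and $s_H$-invariant.
\end{enumerate}

\subsection{Heat kernels and the heat series}
On $\fa/\Gamma$ and on $i\fa$ we use the measure $M^{-1}|\sigma|^2dx$, where $M=(4\pi)^{-N/2}\int_\fa e^{-|x|^2/4}|\varpi|^2dx$. Let $P^+$ be the set of dominant weights and $d(\nu)$ the generalized dimension, as in \cite{OP}. The \emph{compact} and \emph{noncompact heat kernels} are
\begin{align}
p(t,x)&=\frac1{\operatorname{vol}(\fa/\Gamma)}\sum_{\nu\in P^+}d(\nu)\,e^{-t|\nu+\rho|^2}F_{\nu+\rho}(x)&&(t>0,\ x\in\fa),\notag\\
h(t,x)&=C\int_{i\fa}e^{-t\inner\lambda\lambda}F_\lambda(x)\,\frac{d\lambda}{c(\lambda)c(-\lambda)}&&(t<0,\ x\in i\fa).\label{eq:h}
\end{align}
They are the $W$-invariant functions whose Jacobi transform and hypergeometric Fourier transform \cite{Op}, respectively, equal $e^{-t\inner\lambda\lambda}$. Both satisfy $\partial_t=L$. In the geometric case, $e^{t|\rho|^2}p$ is the heat kernel of $U/K$ at time $t$, and $e^{t|\rho|^2}h$ is that of $G/K$ at time $-t$.

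There is a unique formal solution $t^{-N/2}e^{-E_0/t}\sum_ju_j(x)t^j$ of $\partial_t=L$ with $u_j$ holomorphic near $0$ and $u_0(0)=1$. Indeed, the transport equations give $u_0=\varpi/\sigma$, and they determine $u_j/u_0$ up to a homogeneous function of degree $-j$. We call it the \emph{heat series}. In the geometric case it is \eqref{eq:MP}, apart from a constant and the entire factor $e^{t|\rho|^2}$.

\section{The coefficients of the heat series}\label{sec:coeff}

The group $W_a$ acts on functions on $\Gamma$. We regard $E$ and $Q$ as multiplication operators depending on $x$. For $g\in\ell^1=\ell^1(\Gamma)$ set
$$
\Omega g(y)=\sum_{H\not\ni y}k_H\,g(s_Hy),\qquad Ag(y)=\sum_Hk_H\frac{da_H}{a_H(x)}\,g(s_Hy)\,.
$$
The second formula defines a $1$-form in $x$ off the walls. The matrix of $\Omega$ is bounded, symmetric and translation invariant, and its diagonal is zero. Its nonzero entries in one column lie on finitely many lines. Summing along these lines gives
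\begin{equation}\label{eq:basic}
\|\chi\,\Omega\|_{\ell^1\to\ell^1}\le C\tau^{-1/2}\qquad\text{if $|\chi(y)|\le(|y|^2+\tau)^{-1}$ and $\tau\geq 1$.}
\end{equation}
For the same reason $\chi\Omega$ maps $\ell^1$ into the space $\ell^1_*$ with weight $(1+|y|)^{1/2}$.

For $x\in\cD$ define $g_j\in\ell^1$ by
\begin{equation}\label{eq:rec}
g_0=\delta_0,\qquad Q\,g_{j+1}=(j+\Omega)\,g_j\quad(j\ge0).
\end{equation}
At $y\neq0$ this equation gives $g_{j+1}(y)$. The next equation, taken at $y=0$, then gives $g_{j+1}(0)=-\Omega g_{j+1}(0)/(j+1)$. By \eqref{eq:basic}, the $g_j$ are holomorphic $\ell^1$-valued functions on $\cD$ with values in $\ell^1_*$, and $\|g_j\|\le C^jj!$ locally uniformly.

For $w\in W_a$ let $\mathcal P(w)$ be the set of pairs of walls $(H,H')$ with $s_Hs_{H'}=w$.

\begin{Lemma}\label{lem:pairs}
Fix $x$ off the walls, and let $w\ne e$.
\begin{enumerate}
\item[(a)] $\sum_{\mathcal P(w)}k_Hk_{H'}\inner{\nu_H}{\nu_{H'}}/(a_Ha_{H'})=0$. The sum of the absolute values is bounded independently of $w$.
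\item[(b)] Let $C_R(w)$ be the sum of $k_Hk_{H'}(d\log a_{H'}-d\log a_H)$ over the pairs in $\mathcal P(w)$ with $|a_H(0)|\le R$. Then $C_R(w)\to0$ as $R\to\infty$, and $|C_R(w)|\le C\log(2+|w(0)|)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\mathcal P(w)$ is not empty, then $w$ is a rotation or a translation.

For a rotation, all the walls involved contain its fixed space, so $\mathcal P(w)$ has at most $|\Sigma^+|$ elements. The sum in (a) is unchanged when $w$ is replaced by $w^{-1}$. Hence it is invariant under the dihedral group generated by the walls containing the fixed space. Multiplied by the product of their $a_H$, it becomes an anti-invariant polynomial of degree less than the number of these walls. So it vanishes; this is Dunkl's argument \cite{Du}. The map $(H,H')\mapsto(H',s_{H'}H)$ permutes $\mathcal P(w)$ and preserves $k_Hk_{H'}$. Hence $C_R(w)=0$ for large $R$.

For a translation, the pairs are $H=\{\beta=\pi n\}$ and $H'=\{\beta=\pi(n+p)\}$, with $p\ne0$ fixed and $n\in\Z$. The product $k_Hk_{H'}$ is $p$-periodic in $n$. Both sums therefore telescope, being multiples of
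$$
\sum_n k_Hk_{H'}\Big(\frac1{\beta(x)-\pi(n+p)}-\frac1{\beta(x)-\pi n}\Big).
$$
In (b) at most $2|p|$ fractions with distinct indices survive, and these indices tend to infinity with $R$. The bound in (a) follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{Lemma}\label{lem:x}
Put $A'=A-d\log\varpi$. For $x\in\cD$ off the walls and $j\geq0$,
\begin{equation}\label{eq:xeq}
dQ\,g_{j+1}+dg_j=A'g_j\,.
\end{equation}
\end{Lemma}

\begin{proof}
Let $z_j$ be the difference of the two sides, and let $g_{-1}=z_{-1}=0$. We claim that
\begin{equation}\label{eq:z}
Qz_j=(j-1+\Omega)z_{j-1}\qquad\text{whenever $z_{j-1}$ has finite support.}
\end{equation}
Recall that $\Omega=\sum_Hk_Hs_H-(N-l)/2$. Define $\Omega_R$ and $A_R'$ by keeping in the sums over $H$ only the walls with $|a_H(0)|\le R$. By \eqref{eq:reflE},
$$
A'_RQ-QA'_R=\Omega_R\,dQ-dQ\,\Omega_R\,.
$$
Use this identity, \eqref{eq:rec}, and the differential of $Qg_j=(j-1+\Omega)g_{j-1}$. At each point of $\Gamma$ one gets
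$$
Qz_j=(j-1)\,dQ\,g_j+(j-1+\Omega)\,dg_{j-1}+\lim_{R\to\infty}\big[\Omega_R\,dQ\,g_j-A'_R(j-1+\Omega)g_{j-1}\big].
$$
Substituting $dQ\,g_j=z_{j-1}-dg_{j-1}+A'g_{j-1}$, we find
$$
Qz_j=(j-1+\Omega)z_{j-1}+\lim_{R\to\infty}(\Omega_RA'-A'_R\Omega)g_{j-1}\,.
$$
At $y$, the last limit equals $\lim_R\sum_{w\neq e}C_R(w)\,g_{j-1}(w^{-1}y)$. Since $g_{j-1}\in\ell^1_*$, it is zero by Lemma \ref{lem:pairs}(b) and dominated convergence. This proves \eqref{eq:z}.

Suppose now that $z_{j-1}=0$. Then $z_j$ is supported at $0$. If $j=0$, then $z_0(0)=0$ because $A\delta_0(0)=d\log\varpi$. If $j\ge1$, then \eqref{eq:z} for $j+1$, evaluated at $0$, gives $jz_j(0)=0$.
\end{proof}

\begin{Prop}\label{prop:u}
The coefficients of the heat series are $u_j=u_0\sum_{y\in\Gamma}g_j(y)$. In particular, $u_j/u_0$ extends to a $W$-invariant holomorphic function on $\cD$.
\end{Prop}

\begin{proof}
Consider the formal series $Z=\varpi\,t^{-N/2}e^{-E_0/t}\sum_jg_jt^j$. Equations \eqref{eq:rec} and \eqref{eq:xeq} say that
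$$
\partial_tZ=\Big(\frac E{t^2}-\frac{N/2+\Omega}t\Big)Z,\qquad dZ=\Big(A-\frac{dE}t\Big)Z\,.
$$
We take the divergence of the second equation. One has $\Delta E=l/2$, $dE\cdot dE=E$ and $\operatorname{div}A=-\sum k_Ha_H^{-2}s_H$. Lemma \ref{lem:pairs}(a) gives $A\cdot A=\sum k_H^2a_H^{-2}$ on $\ell^1$, the double sums being absolutely convergent. Since $\partial_{\nu_H}(E_y+E_{s_Hy})=a_H(x)$, we also have $A\cdot dE+dE\cdot A=\sum k_Hs_H=\Omega+(N-l)/2$. Therefore
$$
\Delta Z=\sum_H\frac{k_H(k_H-s_H)}{a_H^2}\,Z+\partial_tZ\,.
$$
All coefficients in this identity belong to $\ell^1$. Summing over $\Gamma$ replaces $s_H$ by $1$. By \eqref{eq:schr}, $\sigma^{-1}\sum_yZ(y)$ is a formal solution of $\partial_t=L$. Its coefficients are holomorphic near $0\in\cD$, so it is the heat series. The $W$-invariance follows from the equivariance of \eqref{eq:rec}.
\end{proof}

\section{The functions $b_y$}\label{sec:b}

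Let $x-y\in\cD$, and choose a branch of $u_0$ at $x-y$. The \emph{Borel transform} of the series attached to $y$ is
$$
b_y(\xi)=\sum_{j\geq0}u_j(x-y)\,\frac{(\xi-E_y)^j}{j!}\,.
$$
(Many authors give this name to $b_y'$.) By Proposition \ref{prop:u}, $b_y$ is the sum of the components of the $\ell^1$-valued function
$$
B_y(\xi)=u_0(x-y)\sum_{j\geq0}g_j(x-y)(\,\cdot-y)\,\frac{(\xi-E_y)^j}{j!}\,.
$$
This series converges near $E_y$. By \eqref{eq:rec} and \eqref{eq:xeq}, $B=B_y$ satisfies
\begin{align}
\partial_\xi B&=(E-\xi)^{-1}\Omega\,B\,,\label{eq:ode}\\
d_x(\sigma B)&=(A-dE\,\partial_\xi)(\sigma B)\qquad\text{($x$ off the walls).}\label{eq:iso}
\end{align}

\begin{Prop}\label{prop:ode}
\begin{enumerate}
\item[(a)] Every solution of \eqref{eq:ode} continues along every path in $\C\setminus\{E_y(x):y\in\Gamma\}$. Near each $E_y$ it has at most polynomial growth in sectors. At infinity it is $O(e^{C|\xi|^{1/2}})$ in closed sectors that omit the positive direction.
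\item[(b)] If $x$ is generic, every solution near $E_y$ has the form
\begin{equation}\label{eq:log}
B(\xi)=\frac n{2\pi i}\,\log(\xi-E_y)\,B_y(\xi)+\text{holomorphic},\qquad n\in\C.
\end{equation}
\end{enumerate}
\end{Prop}

\begin{proof}
By \eqref{eq:basic}, the coefficient in \eqref{eq:ode} is a meromorphic function with values in the bounded operators on $\ell^1$. Its poles are simple and lie at the $E_y$. In the sectors considered, $|E_y-\xi|\ge c(|y|^2+|\xi|)$ for large $\xi$, so its norm is $O(|\xi|^{-1/2})$. Part (a) follows from the theory of linear differential equations in a Banach space and Gronwall's lemma.

For generic $x$ the residue at $E_y$ is the operator $\mathsf Ng=-\Omega g(y)\,\delta_y$. Since $\Omega$ has zero diagonal, $\mathsf N^2=0$. Thus $j-\operatorname{ad}\mathsf N$ is invertible for $j\ge1$, with inverse of norm $O(1/j)$. The Frobenius method gives a holomorphic operator $V(\xi)$ with $V(E_y)=1$ such that the solutions are
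\begin{equation}\label{eq:frob}
V(\xi)\big(g+\log(\xi-E_y)\,\mathsf Ng\big),\qquad g\in\ell^1.
\end{equation}
In particular $B_y=u_0(x-y)V\delta_y$, and (b) follows.
\end{proof}

Let $x$ be generic and let $\mathfrak p$ be a path from $E_y$ to $E_{y'}$ whose interior avoids the singular points. The \emph{Stokes constant} $n(\mathfrak p)$ is the number $n$ in \eqref{eq:log}, at $E_{y'}$, for the continuation of $B_y$ along $\mathfrak p$. It is an entire function of $m$.

\begin{Lemma}\label{lem:stokes}
\begin{enumerate}
\item[(a)] $n(\mathfrak p)$ does not change when $x$ and $\mathfrak p$ are deformed continuously.
\item[(b)] $n(\mathfrak p;m)=-n(\mathfrak p^{-1};-m)$, if reciprocal branches of $u_0$ are used for $m$ and $-m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Equation \eqref{eq:iso} persists under continuation. So it holds for the variation $n(\mathfrak p)B_{y'}$ of $B_y$ around $E_{y'}$. As it also holds for $B_{y'}$, we get $dn(\mathfrak p)=0$.

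For (b), let $B$ solve \eqref{eq:ode} for $m$ and let $\widetilde B$ solve it for $-m$. As $\Omega$ is symmetric, $I=\sum_{z\in\Gamma}\Omega B(z)\widetilde B(z)$ is independent of $\xi$. Take $B=B_y$ and $\widetilde B=\widetilde B_{y'}$, both continued along $\mathfrak p$. Letting $\xi\to E_{y'}$ and using \eqref{eq:frob}, we find $I=-n(\mathfrak p;m)/2\pi i$. Letting $\xi\to E_y$, where the residue for $-m$ has the opposite sign, we find $I=n(\mathfrak p^{-1};-m)/2\pi i$.
\end{proof}

Let $0<\theta<2\pi$ and $x\in\cD$, and suppose that the open ray $E_0+e^{i\theta}\R_{>0}$ contains no $E_y$. The \emph{Borel sum} in the direction $\theta$ is
$$
\cS^\theta(t,x)=\frac1t\int_{E_0}^{E_0+e^{i\theta}\infty}e^{-\xi/t}\,b_0(\xi)\,d\xi\qquad(|\arg t-\theta|<\pi/2).
$$
The bounds in Proposition \ref{prop:ode} are locally uniform in $x$. Hence $\cS^\theta$ is holomorphic in $(t,x)$ and equals $u_0e^{-E_0/t}(1+O(t))$ as $t\to0$ along a ray. Borel summation commutes with differentiation \cite{Sa}, so $t^{-N/2}\cS^\theta$ solves $\partial_t=L$.

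Now let $x\in\mathcal C$ be generic. We index by $\cW$ instead of $\Gamma$, so that $E_w=|wx|^2/4$, and we use the branch $\prod|\alpha/\sin\alpha|^{m_\alpha/2}$ of $u_0$. All singular points are real. The sums $\cS^\theta(t,wx)$ with $0<\theta<\pi$ are therefore continuations of one function $\cS_w^+(t)$. Those with $\pi<\theta<2\pi$ define $\cS_w^-(t)$. Both are defined for $t>0$ and for $t<0$. For real $m$ and $t$ they are complex conjugate. Write $n^+(u,w)$ for the Stokes constant of a path from $E_u$ to $E_w$ in the upper half-plane.

\begin{Lemma}\label{lem:detour}
Let $t<0$. Consider the paths from $E_w$ to $-\infty$ along the real axis which avoid each singular point by a small half-circle, above or below. The integral of $t^{-1}e^{-\xi/t}b_w$ along such a path is $\cS^+_w$ plus a linear combination of the $\cS_u^+$ with $E_u<E_w$, whose coefficients do not depend on $t$. Moreover,
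\begin{equation}\label{eq:jump}
\cS_w^+=\cS_w^-+\sum_{E_u<E_w}n^+(w,u)\,\cS_u^-\,.
\end{equation}
\end{Lemma}

\begin{proof}
Suppose that two paths differ only at $E_u$, the first passing above it. By \eqref{eq:log}, the difference of the two integrals is a Stokes constant times the integral of $t^{-1}e^{-\xi/t}b_u$ from $E_u$ along the rest of the path. The first claim follows by induction, as finitely many $E_u$ lie below $E_w$. To obtain \eqref{eq:jump}, start from the upper path and lower the half-circles one at a time, from left to right.
\end{proof}

\section{The function $f$}\label{sec:f}

From now on $m>0$. We study $f(t,x)=(-4\pi t)^{N/2}h(t,x)$.

\begin{Prop}\label{prop:noncompact}
For $t<0$ and $x\in i\fa$ we have $f(t,x)=\cS^\pi(t,x)$.
\end{Prop}

\begin{proof}
On a thin strip $|\Re x|\le\varepsilon$ we have $\Re Q_y\ge|y|^2/8$. So the bound $\|g_j\|\le C^jj!$, and the bound on $B_0/u_0$ along the ray $E_0-\R_{>0}$, are uniform on the strip. Hence $\cS^\pi=u_0e^{-E_0/t}(1+O(t))$ uniformly on the strip, for bounded $t<0$.

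It follows that $(-4\pi t)^{-N/2}\cS^\pi$ is a $W$-invariant solution of $\partial_t=L$ on $i\fa$. It has Gaussian decay together with its derivatives, and it tends to the Dirac measure as $t\to0$. Integration by parts shows that its hypergeometric Fourier transform is $e^{-t\inner\lambda\lambda}$. So it equals $h$.
\end{proof}

\begin{Lemma}\label{lem:rotate}
The function $f$ extends holomorphically to $x\in\cT$ and $0\le\arg t\le\pi$. In $x$ it continues further along every path avoiding the walls.

Let $z\in\overline{\fa^+}$. Take a path of length at most $\varepsilon$ that stays at distance at least $\varepsilon'$ from the walls. Assume that it starts at $x\in\cT$, with $|x-z|\le\varepsilon$ and $\alpha(\Im x)\ge\varepsilon'$ for all $\alpha\in\Sigma^+$. Then, along this path and for $0<t\le t_0$,
\begin{equation}\label{eq:bound}
|f|\le C'\exp\Big(-\frac{|z|^2-C\varepsilon(1+\varepsilon+|z|)}{4t}\Big).
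\end{equation}
Here $C$ depends only on $\Sigma$, and $C'$ is independent of $z$, of $t$ and of the path.
\end{Lemma}

\begin{proof}
Inserting the Harish-Chandra expansion into \eqref{eq:h} gives
\begin{equation}\label{eq:contour}
h(t,x)=C\int_\Lambda e^{-t\inner\lambda\lambda}\,\Psi_\lambda(x)\,\frac{d\lambda}{c(\lambda)}
\end{equation}
with $\Lambda=i\fa$. Consider the contours
$$
\Lambda_{\phi,\eta}=e^{-i\phi}(\fa+i\eta),\qquad 0\le\phi\le\pi/2,\quad\eta\in\rho+\overline{\fa^+}.
$$
On them
$$
\Im\big(e^{i\phi}\inner\mu{\mu+2\lambda}\big)=|\mu|^2\sin\phi+2\inner\mu\eta\ge c|\mu|\,,
$$
and each $\lambda_\beta$ stays at a fixed distance from the negative axis. For $\Re\lambda\in\overline{\fa^+}$ one has $|\inner\mu{\mu+2\lambda}|\ge|\mu|^2$. In both cases, induction in \eqref{eq:HC} gives $|\gamma_\mu(\lambda)|\le C_\xi\, e^{\inner\mu\xi}$ for every $\xi\in\fa^+$, uniformly in $\lambda$. Consequently $\Psi_\lambda(x)$ and the vector $Y$ of (H1) are $O(|e^{i\inner\lambda x}|)$ when $\Im x$ stays in a compact subset of $\fa^+$.

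By Cauchy's theorem we may move $i\fa$ to $\Lambda_{\pi/2,\eta}=\eta+i\fa$, and then decrease $\phi$ to $0$. The integral over $\Lambda_{\phi,\eta}$ converges for $|\arg t-2\phi|<\pi/2$. This gives the extension in $t$. By (H1) and Gronwall's lemma, continuing $\Psi_\lambda$ along a path of length $\varepsilon$ costs a factor $C'e^{C\varepsilon|\lambda|}$. This gives the continuation in $x$.

For $t>0$ take $\phi=0$ and $\eta=\rho+z/2t$, and write $\lambda=\nu+i\eta$. Along the path, the integrand of \eqref{eq:contour} is at most
$$
C'(1+|\lambda|)^{C'}\exp\big(-t|\nu|^2+t|\eta|^2-\inner\eta z+C\varepsilon|\lambda|\big).
$$
Since $t|\eta|^2-\inner\eta z=t|\rho|^2-|z|^2/4t$, integration over $\nu$ yields \eqref{eq:bound}.
\end{proof}

For $w\in\cW$ and $x\in\mathcal C$, let $f_w(t,x)$ be the boundary value of $f(t,\cdot)$ at $wx$, taken from $\cT$. It is analytic in $x$.

\begin{Prop}\label{prop:fw}
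For generic $x\in\mathcal C$ and $0\le\arg t\le\pi$ we have $f_w(t,x)=e^{i\pi k(w)}\cS_w^+(t)$.
\end{Prop}

\begin{proof}
Let $t<0$. Choose $\eta\in\fa^+$ with $\inner\eta y\ne0$ for all $y\in\Gamma\setminus\{0\}$. For $\varepsilon>0$, no $Q_y$ with $y\neq0$ is real on $\fa+i\varepsilon\eta$. So $\cS^\pi(t,\cdot)$ is holomorphic near this affine space. By Proposition \ref{prop:noncompact} it coincides there with $f(t,\cdot)$, where $u_0$ is continued through $\cT$.

Evaluate at $wx+i\varepsilon\eta$ and let $\varepsilon\to0$. Each wall between $\mathcal C$ and $w\mathcal C$ contributes $e^{i\pi k_H}$ to the phase of $u_0$. The singular points to the left of $E_w$ approach the real axis from above or from below. Hence $e^{-i\pi k(w)}f_w$ is one of the integrals in Lemma \ref{lem:detour}:
$$
e^{-i\pi k(w)}f_w=\cS_w^++\sum_{E_u<E_w}c_u\,\cS_u^+\,.
$$
This identity continues through the upper half-plane to $t>0$. As $t\to0^+$, we have $\cS_u^+\sim|u_0(ux)|e^{-E_u/t}$, and the $E_u$ are distinct. On the other hand, \eqref{eq:bound} gives $f_w=O(e^{-(E_w-\varepsilon)/t})$ for every $\varepsilon>0$. So all $c_u$ vanish.
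\end{proof}

Let $\psi$ be an analytic function on $\mathcal C$ that continues along all paths avoiding the walls. For $s\in S$, let $T_s\psi(x)$ be the value at $sx$ of its continuation along the segment from $x$ to $sx$, the wall being avoided on the side $\Im a_s<0$. The other side gives $T_s^{-1}$. We call $\psi$ \emph{regular at $s$} if it extends to an $s$-invariant holomorphic function near the open facet of $\mathcal C$ fixed by $s$. In that case $T_s\psi=\psi$.

\begin{Cor}\label{cor:hecke}
Let $t\neq0$ be real, $w\in\cW$ and $s\in S$.
\begin{enumerate}
\item[(a)] $(T_s+v_s^2)f_w$ is regular at $s$. In particular, $(T_s-1)(T_s+v_s^2)f_w=0$.
\item[(b)] If $ws>w$, then $T_sf_w=f_{ws}$.
\item[(c)] If $ws\notin\cW$, then $f_w$ is regular at $s$.
\end{enumerate}
\end{Cor}

\begin{proof}
In the notation of (H2), $T_s$ fixes $\psi_1$ and multiplies $a_s^{1-2k_s}\psi_2$ by $-v_s^2$. So (a) holds for $x\mapsto\Psi_\lambda(wx)$ in place of $f_w$, when $2k_s\notin\Z$. It holds for all $m$ by continuity and Cauchy's formula on circles around the wall. Integration in \eqref{eq:contour} gives (a).

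In (b) the wall between $w\mathcal C$ and $ws\mathcal C$ is $\{\beta=\pi n\}$, with $\beta<\pi n$ on $w\mathcal C$. A path in $\cT$ passes it with $\Im\beta>0$, which is the side used by $T_s$.

In (c) the common facet lies in a wall through $0$, so it contains a point of $\cD$. Near this point $\cS^\theta(t,\cdot)$, $0<\theta<\pi$, is holomorphic and invariant under the reflection in the facet. By Proposition \ref{prop:fw}, the same holds for $f_w$ near the corresponding point. Hence $T_sf_w=f_w$. By Hartogs' theorem, $f_w$ extends across the whole facet.
\end{proof}

\section{Statement of the resurgence theorem}\label{sec:statement}

\begin{Thm}\label{thm:main}
Let $\Sigma$ be a root system with a positive multiplicity function $m$.
\begin{enumerate}
\item Let $x\in\cD$. The Borel transform $b_0$ of the heat series converges near $E_0$. It continues analytically along every path that avoids the discrete set $\{E_y(x):y\in\Gamma\}$, and it has at most polynomial growth in sectors at these points. For $x\in i\fa$ and $t<0$, the noncompact heat kernel is its Borel sum:
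$$
h(t,x)=(-4\pi t)^{-N/2}\,\cS^\pi(t,x)\,.
$$
\item Let $x\in\fa_\C$ be generic, and let $\mathfrak p$ be a path from $E_y$ to $E_{y'}$. The continuation of $b_y$ along $\mathfrak p$ has the form
$$
\frac{n(\mathfrak p)}{2\pi i}\,\log(\xi-E_{y'})\,b_{y'}(\xi)+\text{holomorphic}.
$$
Suppose that the triple is geometric, and that $u_0$ is taken at each point $x-y$ to be a square root of $\prod_{\alpha\in\Sigma^+}(\alpha/\sin\alpha)^{m_\alpha}$. Then all $n(\mathfrak p)$ are integers.
\item Let $x\in\mathcal C$ be generic, and use the positive branches of $u_0$. If $u,w\in\cW$ and $|ux|<|wx|$, then
$$
n^+(u,w)=-r_{u,w},\qquad n^+(w,u)=\bar r_{u,w},
$$
with $r_{u,w}$ given by \eqref{eq:R} at $v_s=e^{i\pi k_s}$.
\item For generic $x\in\mathcal C$ and all $t>0$, the compact heat kernel is given by the absolutely convergent series
\begin{equation}\label{eq:master}
p(t,x)=(4\pi t)^{-N/2}\sum_{w\in\cW}e^{\mp i\pi k(w)}\,\cS_w^\pm(t)\,.
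\end{equation}
\end{enumerate}
\end{Thm}

\begin{Rem}
Part (1) holds at every point of $G/K$, including the diagonal, where the $E_y$ are given by the closed geodesics of $U/K$. At nongeneric points several $E_y$ coincide, and we do not determine the singularity beyond its polynomial growth. Formula \eqref{eq:master} extends to all $x\in\mathcal C$, because its terms are analytic there by Proposition \ref{prop:fw}. We do not attempt to identify the integers in (2) with counts of gradient trajectories in the space of complex paths.
\end{Rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Part (1) and the first assertion of (2) follow from Propositions \ref{prop:ode} and \ref{prop:noncompact}, by summing the components of $B_y$.

\subsection{The Stokes constants}
Fix $t<0$. Put $\varphi_w=e^{-i\pi k(w)}f_w$ and $\mathsf H_s=v_s^{-1}T_s$. By Corollary \ref{cor:hecke}(a), $\mathsf H_s^{-1}=\mathsf H_s+v_s-v_s^{-1}$ on the $\varphi_w$. Together with parts (b) and (c) of the corollary, this gives
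$$
\mathsf H_s^{-1}\varphi_u=\begin{cases}
\varphi_{us}+(v_s-v_s^{-1})\varphi_u&\text{if }us>u,\\
\varphi_{us}&\text{if }us<u,\\
v_s\varphi_u&\text{if }us\notin\cW.
\end{cases}
$$
On $\mathcal C$ all $Q_y$ with $y\neq 0$ are positive, so $\varphi_e=\cS^\pi$ is real. Complex conjugation exchanges $\mathsf H_s$ and $\mathsf H_s^{-1}$. Hence $\overline{\varphi_{ws}}=\mathsf H_s^{-1}\overline{\varphi_w}$ when $ws>w$. Induction on the length of $w$ and \eqref{eq:R} now give $\overline{\varphi_w}=\sum_ur_{u,w}\varphi_u$. By Proposition \ref{prop:fw}, the conjugate of this identity is
$$
\cS_w^+=\sum_u\bar r_{u,w}\,\cS_u^-\qquad(t<0).
$$
The $\cS_u^-$ have distinct exponential rates as $t\to0$, so they are linearly independent. Comparison with \eqref{eq:jump} shows that $n^+(w,u)=\bar r_{u,w}$ for $E_u<E_w$.

Both sides of this equality are entire in $m$, so it also holds for $-m$. Replacing $m$ by $-m$ inverts the $v_s$. Lemma \ref{lem:stokes}(b) therefore gives $n^+(u,w)=-r_{u,w}$. This proves (3).

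\subsection{Integrality}
Let the triple be geometric. Then $v_s^2=\pm1$ and $e^{2\pi ik(w)}=\pm1$. By \eqref{eq:R}, $e^{i\pi(k(w)-k(u))}r_{u,w}$ is a polynomial in the $v_s^2$ with integer coefficients. So it is an integer.

For generic $x\in\mathcal C$, the square roots specified in (2) are $\pm e^{i\pi k(w)}|u_0(wx)|$. With these branches, (3) shows that all $n^+(u,w)$ are integers. Consider the $\Z$-span of the $B_w$, viewed as solutions on the upper half-plane. By \eqref{eq:log}, a loop around $E_w$ adds to an element of this span an integer multiple of $B_w$. These loops generate the fundamental group of the complement of the singular set. Hence the span is stable under monodromy, and $n(\mathfrak p)\in\Z$ for every path $\mathfrak p$.

The generic points form the complement of countably many complex hyperplanes. So any generic $x\in\fa_\C$ can be joined to a generic point of $\mathcal C$ by a smooth path of generic points. Along it the $E_y$ move without collision and with speed $O(1+|E_y|^{1/2})$, so $\mathfrak p$ can be deformed with them. Lemma \ref{lem:stokes}(a) completes the proof of (2).

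\subsection{The compact heat kernel}
For $t>0$ and $x\in\mathcal C$ set
$$
\Theta(t,x)=\sum_{w\in\cW}e^{-2\pi ik(w)}f_w(t,x)\,.
$$
By \eqref{eq:bound}, the series converges absolutely and locally uniformly. So does its continuation along any path avoiding the walls.

Fix $s\in S$. The terms with $ws\notin\cW$ are regular at $s$ by Corollary \ref{cor:hecke}(c). The other terms come in pairs $w<ws$. Such a pair contributes
$$
e^{-2\pi ik(ws)}(T_s+v_s^2)f_w\,,
$$
which is regular at $s$ as well. The series converges uniformly on circles around the wall, so $\Theta$ is regular at $s$.

The half-turns defining the $T_s$ generate the fundamental group of the quotient by $W_a$ of the complement of the walls \cite{vdL}. Hence $\Theta$ is single-valued and $W_a$-invariant on this complement. It extends across an open part of every wall. By Hartogs' theorem it is an entire function of $x$. Moreover $t^{-N/2}\Theta$ solves $\partial_t=L$, since each of its terms does.

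It remains to let $t\to0^+$. Fix $x_0\in\overline{\mathcal C}$, and choose $\zeta\in\fa$ with $x_0+\varepsilon\zeta\in\mathcal C$ for small $\varepsilon>0$. For small $\varepsilon$, and $x$ close enough to $x_0$, the circles $x+\varepsilon e^{i\vartheta}\zeta$ stay away from the walls. On them, the term of index $w$ is obtained from $\cT$ by continuation along a path of length $O(\varepsilon)$ near $wx_0$. Apply \eqref{eq:bound} with $z=wx_0$. If $\varepsilon$ is small enough, the terms with $wx_0\ne0$ add up to $O(e^{-c/t})$ on these circles, for some $c>0$.

The only possible remaining term has $x_0=0$ and $w=e$. It equals $\cS^{\pi/4}(t,x)$, which is holomorphic near $0$. By the maximum principle,
$$
\Theta=O(e^{-c/t})\ \text{ near $x_0\ne0$},\qquad
\Theta=u_0e^{-E_0/t}(1+O(t))+O(e^{-c/t})\ \text{ near $0$}.
$$
Since $\overline{\mathcal C}$ is compact, $(4\pi t)^{-N/2}\Theta$ tends to the Dirac measure on $\fa/\Gamma$. By the heat equation its Jacobi coefficients are then $e^{-t|\nu+\rho|^2}$, so it equals $p$. Proposition \ref{prop:fw} turns this into \eqref{eq:master} with the upper signs. The lower signs follow by complex conjugation. \qed

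\section{Examples}\label{sec:ex}

\begin{Ex}[Spheres]
For the unit sphere of dimension $N\geq2$, all walls have $k_H=k=(N-1)/2$. The set $\cW$ consists of one element $w_j$ of each length $j\geq0$. The corresponding geodesics have lengths $x,\ 2\pi-x,\ 2\pi+x,\dots$ With $v=e^{i\pi k}$, the recursion \eqref{eq:R} is solved by $r_{w_i,w_j}=v^{j-i-1}(v-v^{-1})$ for $i<j$. Hence
$$
n^+(w_0,w_j)=-2i\sin(\pi k)\,e^{i\pi k(j-1)}\qquad(j\geq1).
$$
These constants vanish for odd $N$. For even $N$ they become $\pm2$ in the normalization of Theorem \ref{thm:main}(2).
\end{Ex}

\begin{Ex}[Even and odd multiplicities]
If all $k_H$ are integers, then $v_s=v_s^{-1}$ and $r_{u,w}=\delta_{u,w}$. For generic $x$ the Borel transforms are entire, and $\cS_w^+=\cS_w^-$. For a compact Lie group, \eqref{eq:master} is then the classical method of images \cite{Do,Cam}.

Suppose instead that $\Sigma$ is irreducible and that its highest root $\beta$ has odd multiplicity, as for $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$. Let $s$ be the reflection in $\{\beta=\pi\}$. Then $n^+(e,s)=-2i\sin(\pi m_\beta/2)\ne0$. So the heat series diverges at every generic point of $\mathcal C$.
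\end{Ex}

\begin{Ex}[The diagonal in type $A_2$]
Let $\Sigma=A_2$, $m=2k$ and $x=0$, and normalize the roots by $|\beta|=\pi$. In a suitable basis of $\Gamma$ we have $Q_{(a,b)}=a^2+ab+b^2$. The function $g_1$ equals $k/Q$ at the nonzero points of the three root lines, $-\pi^2k^2$ at the origin, and $0$ elsewhere. Thus $u_1(0)=\pi^2k(1-k)$.

At the point $n\ne0$ of a root line, and at the point $(a,b)$ with $a,b\ge1$, the values of $g_2$ are respectively
$$
\frac{k+k^2}{n^4}+\frac{\pi^2k^2(1-3k)}{3n^2}\qquad\text{and}\qquad k^2\,\frac{a^2+b^2+(a+b)^2}{a^2b^2(a+b)^2}\,.
$$
The sum of the second expression over $a,b\ge1$ is $4k^2\zeta(4)$. Proposition \ref{prop:u} then gives
$$
u_2(0)=\frac{\pi^4}{30}\,k(k-1)(15k^2-21k-2)\,.
$$
Both coefficients vanish for the group $\mathrm{SU}(3)$, where $k=1$. For $\mathrm{SU}^*(6)/\mathrm{Sp}(3)$, where $k=2$, they are $-2\pi^2$ and $16\pi^4/15$. The same values are found by integrating the Gaussian in \eqref{eq:h} against the polynomial Plancherel density of that space.
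\end{Ex}

\begin{thebibliography}{99}
\bibitem{BB} R. Balian and C. Bloch, Solution of the Schr\"odinger equation in terms of classical paths, Ann. Physics 85 (1974), 514--545.
\bibitem{BJL} W. Balser, W. B. Jurkat and D. A. Lutz, On the reduction of connection problems for differential equations with an irregular singular point to ones with only regular singularities I, SIAM J. Math. Anal. 12 (1981), 691--721.
\bibitem{Cam} R. Camporesi, Harmonic analysis and propagators on homogeneous spaces, Phys. Rep. 196 (1990), 1--134.
\bibitem{Cha} F. Chapon, Affine Dunkl processes of type $\widetilde A_1$, Ann. Inst. H. Poincar\'e Probab. Statist. 48 (2012), 854--870.
\bibitem{Che} I. Cherednik, Elliptic quantum many-body problem and double affine Knizhnik--Zamolodchikov equation, Comm. Math. Phys. 169 (1995), 441--461.
\bibitem{De} V. V. Deodhar, On some geometric aspects of Bruhat orderings II, J. Algebra 111 (1987), 483--506.
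\bibitem{Do} J. S. Dowker, When is the `sum over classical paths' exact?, J. Phys. A 3 (1970), 451--461.
\bibitem{Du} C. F. Dunkl, Differential-difference operators associated to reflection groups, Trans. Amer. Math. Soc. 311 (1989), 167--183.
\bibitem{Dn} G. V. Dunne, Borel summation and analytic continuation of the heat kernel on hyperbolic space, arXiv:2109.03897.
\bibitem{HO} G. J. Heckman and E. M. Opdam, Root systems and hypergeometric functions I, Compositio Math. 64 (1987), 329--352.
\bibitem{HS} G. Heckman and H. Schlichtkrull, Harmonic Analysis and Special Functions on Symmetric Spaces, Academic Press, 1994.
\bibitem{K} M. Kontsevich, Exponential integrals, Lefschetz thimbles and linear resurgence, ReNewQuantum seminar, 30 June 2020.
\bibitem{vdL} H. van der Lek, The homotopy type of complex hyperplane complements, thesis, Nijmegen, 1983.
\bibitem{LLT} S. Li, Y. Li and X. Tang, Heat kernel and resurgence, arXiv:2606.21909.
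\bibitem{OP} G. \'Olafsson and A. Pasquale, Ramanujan's Master theorem for the hypergeometric Fourier transform associated with root systems, J. Fourier Anal. Appl. 19 (2013), 1150--1183.
\bibitem{Op} E. M. Opdam, Harmonic analysis for certain representations of graded Hecke algebras, Acta Math. 175 (1995), 75--121.
\bibitem{Ro} M. R\"osler, Generalized Hermite polynomials and the heat equation for Dunkl operators, Comm. Math. Phys. 192 (1998), 519--542.
\bibitem{Sa} D. Sauzin, Introduction to 1-summability and resurgence, arXiv:1405.0356.
\bibitem{So} W. Soergel, Kazhdan--Lusztig polynomials and a combinatoric for tilting modules, Represent. Theory 1 (1997), 83--114.
\bibitem{T} X. Tang, Resurgence and complex geodesics for the Heisenberg heat kernel, arXiv:2609.23608.
\bibitem{Xu} X. Xu, Stokes phenomenon and Yang--Baxter equations, Comm. Math. Phys. 377 (2020), 149--159.
\end{thebibliography}

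\end{document}
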